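# Complete Ricci shrinkers with unbounded curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct complete gradient shrinking Ricci solitons with unbounded sectional curvature in every real dimension at least 16. The basic example is Kähler of complex dimension 8. In higher dimensions the curvature can grow faster than any prescribed power of the distance.

## 1. Introduction

A *Ricci shrinker* is a complete Riemannian manifold with a function $f$ such that $\mathrm{Ric}+\nabla^2f=\frac12g$. Li and Wang [LW1] developed the analysis of shrinkers with no curvature assumption. They proved a dichotomy: either the geometry is bounded and Perelman's entropy $\boldsymbol\mu(g,\tau)$ tends to $0$ as $\tau\to0$, or the limit is at most $-\delta_0(n)<0$. They left open whether the second case occurs.

The best previous results on this question are upper bounds.

* Shrinkers of dimension at most three are classified and have bounded curvature.
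* In dimension four, bounded scalar curvature implies bounded curvature [MW1], and shrinkers that are singularity models have at most quadratic curvature growth [CFSZ].
* In every dimension, bounded Ricci curvature implies at most polynomial curvature growth [MW2].
* Kähler shrinkers have bounded curvature in complex dimension two [LW2], and bounded scalar curvature in every dimension [LZ].
* In dimension five, bounded scalar curvature and entropy greater than $-\log2$ imply bounded curvature [LOQW].

To my knowledge, no shrinker with unbounded curvature was known. Fix a base point $o$, and let $\mathcal K(r)$ be the supremum of the sectional curvatures on $B(o,r)$.

**Theorem 1.** *There are a complete Kähler–Ricci shrinker of complex dimension $8$ and a number $\kappa>0$ such that $\mathcal K(r)\ge r^\kappa$ for all large $r$. Taking products with $\mathbb R^j$ gives shrinkers with unbounded curvature in every real dimension at least $16$.*

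**Theorem 2.** *For every $\kappa>0$ there is a complete Kähler–Ricci shrinker with $\mathcal K(r)\ge r^\kappa$ for all large $r$.*

Thus the second case of the Li–Wang dichotomy occurs. By [LZ] the examples have bounded scalar curvature, so the theorem of [MW1] fails in high dimensions. Theorem 2 shows that the general bound $R\le C(1+r^2)$ on scalar curvature has no analogue for the full curvature tensor, with any exponent independent of the dimension. We do not settle real dimensions 4 to 15, and we do not prove that the examples arise as singularity models.

**Idea.** Near infinity our manifolds are bundles whose fibre is a Fano manifold with no Kähler–Ricci soliton. We twist the bundle so that the total space is nevertheless stable. Towards infinity, the fibre metrics approximately follow the Kähler–Ricci flow. This crushes certain orbits of an orthogonal group that has no fixed points, which forces large curvature.

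**Sources.** The algebraic point of view is that of Sun–Zhang [SZ]. Type II Kähler–Ricci flows on unstable spherical varieties were found in [LTZ]. Unstable blow-ups of quadrics, and the dependence of stability on a weight, appear in [D2, D3]. The estimates use ideas from [WZ1], [CK], [DeS] and Perelman's gradient estimate [ST]. The existence statement, Theorem 3(a) below, may overlap with the recent preprint [WZ2]. I have not compared the two, and I claim no priority for that statement.

## 2. A family of manifolds and a criterion

### 2.1. Polyhedral data

Fix positive integers $k,d$ and $\alpha_i,\beta_i$ $(1\le i\le d)$, with the $\alpha_i$ distinct and at most $k$. Write
$$v=(p,q,s)\in\mathbb R\times\mathbb R^d\times\mathbb R,\qquad x=(p,q),\qquad\theta=(q,s),$$
and put $x_0=(k,0)$, $v_0=(k,0,0)$. Let $(\ell_j)$ be the following list of affine functions.

* **(a)** $b_i=k+1-p+q_i$ for $0\le i\le d$, where $q_0=0$.
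* **(b)** $\alpha_i+q_i$ and $\beta_i-q_i$ for $1\le i\le d$.
* **(c)** $1+s$, and finitely many further functions of the form (positive integer) $+\,s\,+$ (integral linear form in $q$). Repetitions are allowed.

Put $n_j=\ell_j(v_0)\in\mathbb Z_{>0}$. Let $P=\{p\ge0,\ \ell_j\ge0\text{ for all }j\}$. Let $\Delta\subset\mathbb R^{1+d}$ be the polytope defined in the same way using only (a) and (b). The slice of $P$ at any large $s$ is $\Delta$. We assume the Delzant condition:

**(D)** At each point of $P$, the differentials of those functions among $p,\ell_j$ that vanish there are part of a basis of $\mathbb Z^{d+2}$.

The analogous condition always holds for $\Delta$. In the coordinates $b_0,\dots,b_d$, the differentials are $\pm db_i$ and $\pm(db_i-db_0)$, and any independent set of these is part of an integral basis. A dependence would force $b_0$ to take two of the distinct values $0,k+1,\alpha_1,\dots,\alpha_d$, or a negative value $-\beta_i$.

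Define measures on $P$ and $\Delta$ by
$$dm=p^k\prod_j\ell_j^{n_j-1}\,dv,\qquad dm_\Delta=p^k\prod_{\rm(b)}\ell_j^{n_j-1}\,dx .$$
There are unique probability measures
$$\nu=Ce^{-\xi\cdot\theta}m\ \text{ with }\int\theta\,d\nu=0,\qquad\nu_*=C'e^{\zeta\cdot x}m_\Delta\ \text{ with }\int x\,d\nu_*=x_0 .$$
Indeed, $\xi=(\xi_q,\xi_s)$ minimizes $\int e^{-\xi\cdot\theta}dm$ on $\{\xi_s>0\}$, and $\zeta$ minimizes $\int e^{\zeta\cdot(x-x_0)}dm_\Delta$. Both functions are strictly convex and proper. Let $\gamma$ be the $p$-component of $\zeta$.

In §2.2 we attach to these data a complex manifold $X$ of dimension $n=k+d+2+\sum_j(n_j-1)$.

**Theorem 3.** *Assume (D) and $\int p\,d\nu>k$.*

*(a) $X$ carries a complete Kähler–Ricci shrinker.*

*(b) If also $\gamma>0$, this shrinker satisfies*
$$\liminf_{r\to\infty}\frac{\log\mathcal K(r)}{\log r}\ge\frac{2k\gamma}{k+1}.$$

### 2.2. The manifold

Attach a block of variables $z\in\mathbb C^{k+2}$ to $p$, and a block $w_j\in\mathbb C^{n_j}$ to each $\ell_j$. The blocks attached to $b_0,\dots,b_d$ are scalars. Let $W$ be their product.

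Consider the torus that scales each block. Let $H$ be the subtorus on which the characters $(dp(v),d\ell_j(v))$, $v\in\mathbb Z^{d+2}$, are trivial. The character $\chi=(p(v),\ell_j(v))|_H$ is independent of $v$. A point is $\chi$-semistable exactly when the functions attached to its vanishing blocks have a common zero in $P$. By (D), $H$ acts freely on the semistable set. So the quotient is a smooth toric variety, projective over its affinization, and $\chi$ is relatively ample.

The vector $\hat z=z/W$ is $H$-invariant. In the quotient define
$$X=\{z_1^2+\dots+z_{k+2}^2=W^2\}.$$
Every $b_i$ is positive on $P\cap\{p=0\}$, so $z$ and $W$ never vanish together. Hence $z\ne0$ on $X$, and $X$ is smooth. It is irreducible. Adjunction, with $v=v_0$, gives $-K_X=\chi|_X$.

The open set $X^\circ=\{w_j\neq0\text{ for all }j\}$ is a product $Q\times B$. Here $Q=\{\sum\hat z_a^2=1\}$, and $B$ is a principal bundle over $\prod\mathbb P^{n_j-1}$ with group $T=(\mathbb C^*)^{d+1}$. This set is the open orbit of
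$$\mathbf G=SO(k+2,\mathbb C)\times\prod SL(n_j,\mathbb C)\times T .$$
"Invariant" will mean invariant under the standard maximal compact subgroup. Its orbits in $X^\circ$ are parametrized by $Y=(\rho,y,\tau)$ with $\rho\ge0$, where
$$\cosh\rho=|\hat z|^2,\qquad(y,\tau)=\sum_j(\nabla_\theta\ell_j)\log|w_j|^2 .$$
We extend invariant functions evenly in $\rho$.

The recession cone of $P$ is the positive $s$-axis. So the $H$-invariant polynomials are generated by the products of one coordinate from each block of type (c). Consequently $e^\tau=\prod_{\rm(c)}|w_j|^2$ is proper on $X$.

### 2.3. Invariant metrics

Let $\omega_j$ be the Fubini–Study form of $\mathbb P^{n_j-1}$. Let $dV_0$ be the product of the $SO(k+2,\mathbb C)$-invariant volume form on $Q$, the Haar measure of $T$, and the Fubini–Study volume forms. An invariant Hermitian metric on $-K_X$ is a volume form, which we write on $X^\circ$ as $e^{-\varphi(Y)}dV_0$.

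For a lattice point $v\in P$, the expression $|z|^{2p}\prod|w_j|^{2\ell_j(v)}$ is a sum of squares of anticanonical sections. Substituting $z=W\hat z$ in the residue form shows that the sum of their squared norms is a constant times
$$(\cosh\rho)^pe^{\theta\cdot(y,\tau)-\varphi}.$$
The sections belonging to the vertices of $P$ have no common zero. Therefore, with $h(Y)=\max_{\text{vertices}}\big(p|\rho|+\theta\cdot(y,\tau)\big)$,
$$\varphi-h\text{ is bounded on }X^\circ\cap K\text{ for every compact }K\subset X.\tag{2.1}$$

Every compact orbit in $X^\circ$ contains a point with $\hat z=(\cosh\frac\rho2,i\sinh\frac\rho2,0,\dots,0)$ lying over the origins of the standard charts of the $\mathbb P^{n_j-1}$. Near this point write
$$(\hat z_1,\hat z_2)=\Big(1-\sum_{a\ge3}\hat z_a^2\Big)^{1/2}(\cosh\sigma_0,i\sinh\sigma_0),$$
so that
$$\cosh\rho=\Big|1-\sum_{a\ge3}\hat z_a^2\Big|\cosh(\sigma_0+\bar\sigma_0)+\sum_{a\ge3}|\hat z_a|^2.$$
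Let $\sigma_1,\dots,\sigma_{d+1}$ be logarithmic fibre coordinates on $B$. At this point the curvature form of the Hermitian metric is
$$\omega=i\sum\varphi_{ab}\,d\sigma_a\wedge d\bar\sigma_b+\frac{\varphi_\rho}{\sinh\rho}\,i\sum_{a\ge3}d\hat z_a\wedge d\bar{\hat z}_a+\sum_j\ell_j(\nabla\varphi)\,\omega_j.\tag{2.2}$$
If $\omega$ is Kähler, then $D^2\varphi>0$. We then regard $(p,q,s)=\nabla\varphi$ as functions on $X^\circ$.

The components $\theta_a$ of $\theta$ extend smoothly to $X$ as Killing potentials. The fields $V_a=\nabla^{1,0}\theta_a$ are the generators of $T$. They act on invariant functions by differentiation in $(y,\tau)$. In particular $|\partial s|^2=\varphi_{\tau\tau}$.

Let $E$ be the sum of the squared lengths of the standard generators of $\mathfrak{so}(k+2)$. At the point above, the nonzero holomorphic generators are $-i\partial_{\sigma_0}$, $\cosh\frac\rho2\,\partial_{\hat z_a}$ and $i\sinh\frac\rho2\,\partial_{\hat z_a}$ for $a\ge3$. So, up to a constant factor,
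$$E=\varphi_{\rho\rho}+k\coth\rho\;\varphi_\rho.\tag{2.3}$$
The group has no fixed point in $X$, because $[z]:X\to\mathbb P^{k+1}$ is equivariant. Thus $E>0$ everywhere.

## 3. Theorem 3 implies Theorems 1 and 2

Under $\nu$, the conditional density of $p$ given $\theta$ is proportional to $p^k$ on $[0,k+1+\min_{0\le i\le d}q_i]$. Hence
$$\int p\,d\nu=\frac{k+1}{k+2}\int\Big(k+1+\min_{0\le i\le d}q_i\Big)d\nu.\tag{3.1}$$

### Proof of Theorem 1

Take $k=3$, $d=1$, $\alpha_1=1$, $\beta_1=2$, and the list
$$4-p,\quad4-p+q,\quad1+q,\quad2-q,\quad1+s,\quad2+s-q .$$
The last two functions vanish together only when $q=1$. There, at most one further function vanishes, namely $p$ or $4-p$. So (D) holds, and $n=8$.

Write $q_\pm=\max(\pm q,0)$. Let $\nu_0$ be the probability measure of the form $Ce^{\zeta'q}m_\Delta$ with $\int q\,d\nu_0=0$. We claim that
$$\int q_-\,d\nu<\tfrac14<\int q_-\,d\nu_0.\tag{3.2}$$
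Formula (3.1) also holds for $\nu_0$, so the claim gives $\int p\,d\nu>3>\int p\,d\nu_0$. The barycenter of an exponential tilt is the gradient of a strictly convex function of the exponent. Hence $\gamma\,(3-\int p\,d\nu_0)>0$, so $\gamma>0$ and Theorem 3 applies.

To prove (3.2), we use a comparison principle.

**(C)** *If $\pi_1,\pi_2$ are positive probability densities on an interval and $\pi_1/\pi_2$ is log-concave, then $\int q_\pm\pi_1\le\int q_\pm\pi_2$ for at least one choice of sign.*

Indeed, $\{\pi_1\ge\pi_2\}$ is an interval. So the difference of the distribution functions is nonpositive to the left of some point $q_*$ and nonnegative to its right. Integrating gives the inequality for $q_-$ if $q_*\ge0$, and for $q_+$ if $q_*\le0$.

Put $g(q)=(2-q)(1-q_-/4)^4$ on $(-1,2)$, and $\vartheta=1/\xi_s$. Up to exponential factors, the $q$-marginal of $\nu_0$ is $g$. Integrating out $s$ shows that the $q$-marginal of $\nu$ is, in the same sense, $g\varpi$, where
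$$\varpi(q)=1+\vartheta-q\quad(q\le1),\qquad\varpi(q)=\vartheta e^{(1-q)/\vartheta}\quad(q\ge1).$$
The conditional mean of $1+s$ given $q$ is $\vartheta+\vartheta^2/(1+\vartheta-q)$ for $q\le1$, and $2\vartheta+q-1$ for $q\ge1$. This function is convex. Since $q$ and $s$ have mean zero, Jensen's inequality gives $1\ge\vartheta+\vartheta^2/(1+\vartheta)$. Thus $\vartheta\le1/\sqrt2<3/4$.

Define
$$\varpi_1=\begin{cases}(2-q)(8+q),&q\le1,\\5+4(2-q)^2,&q\ge1,\end{cases}\qquad\qquad\varpi_2=(5-q)^2 .$$
The function $\varpi_2$ is log-concave. So is $\varpi/\varpi_1$, for the following reasons. It is $C^1$. On $[1,2]$, $\log\varpi$ is affine and $\log\varpi_1$ is convex. On $[-1,1]$,
$$\frac1{(1+\vartheta-q)^2}-\frac1{(2-q)^2}\ge\frac{16}{121}-\frac19>\frac1{49}\ge\frac1{(8+q)^2}.$$

The remaining integrals are rational numbers. Put
$$I_j=\int_0^1t^j(1-t/4)^4dt=\tfrac1{j+1}-\tfrac1{j+2}+\tfrac3{8(j+3)}-\tfrac1{16(j+4)}+\tfrac1{256(j+5)} .$$
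To six places, $I_0,\dots,I_4$ are $0.610156,\ 0.248568,\ 0.148475,\ 0.104060,\ 0.079526$. We obtain:

| | $i=1$ | $i=2$ |
|---|---|---|
| $\int g\varpi_i$ | $\frac{277}{12}+32I_0+28I_1+4I_2-I_3=50.058\ldots$ | $38+50I_0+45I_1+12I_2+I_3=81.579\ldots$ |
| $\int q_+g\varpi_i$ | $12.4$ | $21.6$ |
| $\int q_-g\varpi_i$ | $32I_1+28I_2+4I_3-I_4=12.448\ldots$ | $50I_1+45I_2+12I_3+I_4=20.437\ldots$ |

Both normalized moments are less than $1/4$ for $i=1$, and both exceed $1/4$ for $i=2$. Under each of $\nu$ and $\nu_0$, the means of $q_+$ and $q_-$ agree. Two applications of (C) now give (3.2). ∎

### Proof of Theorem 2

Fix an integer $d>\kappa/2$. Take $\alpha_i=\beta_i=k-d+i$ and let $k\to\infty$. In the coordinates $(b_0,\dots,b_d)\in\mathbb R_{\ge0}^{d+1}$, the density of $m_\Delta$ is proportional to
$$\Big(1+\frac{1-b_0}k\Big)_+^k\ \prod_{i=1}^d\Big(1-\frac{q_i^2}{\alpha_i^2}\Big)_+^{\alpha_i-1}.$$
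This is bounded by $e^{1-b_0}$ and converges to it pointwise.

For $\zeta^\infty=(d,-1,\dots,-1)$ we have
$$e^{1-b_0}e^{\zeta^\infty\cdot(x-x_0)}=e^{d+1}e^{-(b_0+\dots+b_d)} .$$
The barycenter of this density is $b_0=\dots=b_d=1$, which is $x_0$. By dominated convergence, the convex functions defining $\zeta$, with the above normalization, converge uniformly near $\zeta^\infty$. Their limit has a strict minimum there. Hence $\gamma\to d$. Fix $k$ with $2k\gamma/(k+1)>\kappa$.

For the functions of type (c), take $1+s$ and $M$ copies of each of the functions $k+2+s\pm q_i$. The latter are positive on $\Delta\times[-1,\infty)$. So $P=\Delta\times[-1,\infty)$ and (D) holds. The number $\gamma$ does not depend on $M$.

Write $d\nu=e^{-\Psi}dv$. Then $\Psi$ is strictly convex, and
$$D^2\Psi\ge\frac{2M(k+1)}{(2k+2+s)^2}\sum_i dq_i^2 .$$
Under $\nu$, the variable $1+s$ is nonnegative and log-concave with mean $1$, so its second moment is at most $2$. The Brascamp–Lieb inequality [BL] gives
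$$\int q_i^2\,d\nu\le\int(D^2\Psi)^{-1}(dq_i,dq_i)\,d\nu\le C/M .$$
By (3.1), $\int p\,d\nu\to(k+1)^2/(k+2)>k$ as $M\to\infty$. So Theorem 3 applies for large $M$. ∎

## 4. Existence: proof of Theorem 3(a)

We use the normalization $\mathrm{Ric}(\omega)+i\partial\bar\partial f=\omega$, which differs from that of §1 by scaling. We write $\Delta_\omega=\mathrm{tr}_\omega\, i\partial\bar\partial$. Constants in this section are independent of the large integer $N$.

### 4.1. Compact solitons of growing dimension

Add the function $N-s$ to the list, with a block $w_\infty\in\mathbb C^N$. The polytope $P_N=P\cap\{s\le N\}$ satisfies (D). The construction of §2.2 therefore gives a Fano manifold $X_N$, to which §2.3 applies. It contains $X$ as the submanifold $\{w_\infty\in\mathbb C^*e_1\}$.

The functions $\chi_N(s)=(1-s/N)_+^{N-1}e^{(N-1)s/N}$ are at most $1$, and tend to $1$ in $C^\infty_{\rm loc}$. Let
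$$\nu_N=C_N\chi_Ne^{-\xi_N\cdot\theta}m=:e^{-F_N(\theta)}m$$
be the probability measure of this form with $\int\theta\,d\nu_N=0$. By dominated convergence and strict convexity, $\xi_N\to\xi$. Hence $F_N\to\xi\cdot\theta+\text{const}$ in $C^\infty_{\rm loc}$, and for some $\varepsilon_0>0$ and all large $N$,
$$\int p\,d\nu_N\ge k+\varepsilon_0.\tag{4.1}$$

We apply Delcroix's criterion [D1, Theorem A]. For a spherical Fano manifold, let $\Sigma$ be the sum of the positive roots not orthogonal to the moment polytope. Let $\Xi$ be the cone dual to minus the valuation cone. A Kähler–Ricci soliton with a given equivariant vector field exists if and only if the barycenter of the polytope, for the correspondingly tilted Duistermaat–Heckman measure, lies in the relative interior of $\Sigma+\Xi$. The soliton may be taken invariant under the maximal compact subgroup [DaS].

For $X_N$ the data are as follows.

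* The open orbit is the product of the rank one symmetric space $Q$ and a horospherical space. So $X_N$ is spherical and $\Xi=\mathbb R_{\ge0}(1,0,0)$.
* Reducing modulo $\sum z_a^2-W^2$, a pluri-anticanonical section is a sum of products of harmonic polynomials in $z$ and homogeneous polynomials in the other blocks. So the moment polytope is $P_N$, with $p$ recording the harmonic degree and $\theta$ the $T$-weight.
* The factor $SO(k+2)$ contributes $k$ positive roots, whose sum is $k$ times the highest weight of the standard representation. Similarly $SL(n_j)$ contributes $n_j-1$ roots, with sum $n_j$ times the corresponding weight. So $\Sigma=v_0$, and the Duistermaat–Heckman measure is proportional to $(N-s)^{N-1}m$.

By (4.1), $X_N$ has an invariant soliton $\omega_N$ whose potential is linear in $\theta$. By (2.2), after adding a constant, its function $\varphi=\varphi_N$ solves
$$\Big(\frac{\varphi_\rho}{\sinh\rho}\Big)^k\prod_j\ell_j(\nabla\varphi)^{n_j-1}\,e^{-F_N(\theta)}\det D^2\varphi=e^{-\varphi}.\tag{4.2}$$
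Here $j$ runs over the original list.

A hat over a polyhedron will denote its union with its reflection in $\{p=0\}$. These unions are convex. By (2.1), $\nabla\varphi$ is a diffeomorphism onto $\operatorname{int}\hat P_N$. By (4.2), it pushes the measure
$$d\mu=e^{-\varphi}\sinh^k\!\rho\,dY\quad\text{on }\{\rho>0\}$$
forward to $\nu_N$. Acting by $T$, we arrange that $\nabla\varphi(0)=0$.

### 4.2. Gradient bounds

We claim that
$$|\partial s|^2\le1+s,\qquad|\partial q_i|^2\le\alpha_i(\alpha_i+q_i).\tag{4.3}$$
Let $L$ be the drift Laplacian of the compact soliton, and let $G=|\partial\theta_a|^2$. Differentiating the equation once and twice along $V_a$ gives
$$L\theta_a=-\theta_a,\qquad LG=|\partial\bar\partial\theta_a|^2-G .$$
Suppose $\theta_a+b>0$ for a constant $b$, and let $\Lambda=\max G/(\theta_a+b)>0$. At a maximum point $\bar\partial G=\Lambda\bar\partial\theta_a$. This says that $V_a$ is an eigenvector of $\partial\bar\partial\theta_a$ with eigenvalue $\Lambda$. Therefore, at that point,
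$$0\ge L\big(G-\Lambda(\theta_a+b)\big)\ge\Lambda^2-\Lambda b .$$
So $\Lambda\le b$. Since $s\ge-1$ and $q_i\ge-\alpha_i$, this proves (4.3).

### 4.3. Bounds on the potential

**Step 1: $\int\rho\,d\mu\le C$.** Integration by parts and (4.1) give
$$k\int(\coth\rho-1)\,d\mu=\int p\,d\nu_N-k\ge\varepsilon_0.\tag{4.4}$$
By Prékopa's theorem, the density of $\rho$ under $\mu$ is $\varrho=e^{-\Gamma}\sinh^k\rho$ with $\Gamma$ even and convex.

Suppose $\Gamma'(2/\delta)\le k+\delta$ for some $\delta\in(0,1)$. Then $(\log\varrho)'\ge-\delta$ on $(0,2/\delta]$. Since $\int\varrho=1$, this gives $\varrho\le2\delta$ on $(0,1/\delta]$. On $(0,1]$ we also have $0\le\Gamma'\le k+1$, so $\varrho\le C\delta\rho$ there. Hence
$$\int(\coth\rho-1)\,d\mu\le C\delta+\coth(1/\delta)-1 .$$
For a fixed small $\delta$ this contradicts (4.4). So $\Gamma'>k+\delta$ on $[2/\delta,\infty)$. It follows that $\varrho$ has uniformly exponentially small tails, which proves Step 1.

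**Step 2: interior bounds.** Let $u\ge0$ be the Legendre transform of $\tilde\varphi=\varphi-\varphi(0)\ge0$. Integration by parts gives
$$\int u\,d\nu_N\le\int Y\cdot\nabla\varphi\,d\mu=d+2+k\int\rho\coth\rho\,d\mu\le C .$$
By convexity, $u$ is uniformly bounded near $v_0$. So $\tilde\varphi\ge k|\rho|+c|Y|-C$. Also $\tilde\varphi\le h$ on $\{\tau\le0\}$, because there $h$ is the support function of $\hat P$.

Since $e^{\varphi(0)}=\int_{\rho>0}e^{-\tilde\varphi}\sinh^k\rho\,dY$, these two bounds give $|\varphi(0)|\le C$. Thus
$$\varphi\ge k|\rho|+c|Y|-C.\tag{4.5}$$

**Step 3: bounds up to the boundary.** By (4.5), $\int|\nabla u|^l\,d\nu_N=\int|Y|^l\,d\mu\le C_l$ for every $l\ge1$. On $P\cap\{s\le R\}$, a small negative power of the density of $\nu_N$ has uniformly bounded integral. Hölder's inequality therefore bounds $\nabla u$ in $L^{d+3}(dv)$ on this set. Morrey's inequality gives
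$$u\le C_R\quad\text{on }\hat P\cap\{s\le R\}.\tag{4.6}$$
Applying this at the vertices of $P$ gives $\varphi\ge h-C$.

By (4.3), $\varphi_{\tau\tau}\le1+\varphi_\tau$, so $\tilde\varphi(0,0,R)\le e^R$. Since $\nabla\varphi\in\hat P$, we get $\tilde\varphi(Y)\le e^R+h(\rho,y,\tau-R)$ for $\tau\le R$. Consequently
$$|\varphi-h|\le C_R\quad\text{on }\{\tau\le R\}.\tag{4.7}$$
Finally, $s=\varphi_\tau$ and $\tau=u_s$. Convexity, (4.6) and (4.7) therefore yield
$$\{\tau\le R\}\subset\{s\le C_R\},\qquad\{s\le R\}\subset\{\tau\le C_R\}.\tag{4.8}$$

### 4.4. Second order bounds and the limit

Now work on $X$. Put $\omega=\omega_N|_X$. Fix one large $N_0$, and let $\omega_0=\omega_{N_0}|_X$ and $\phi=\varphi_N-\varphi_{N_0}$. Then
$$\omega=\omega_0+i\partial\bar\partial\phi,\qquad\omega^n=e^{F(\theta)-\phi}dV,\qquad\mathrm{Ric}(\omega)=\omega-i\partial\bar\partial F(\theta),$$
where $F=F_N$ and $dV$ is a fixed smooth volume form.

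By (4.8), $\{s\le R\}$ lies in a fixed compact set. On $\{s\le R\}$, the functions $\phi$ and $\theta$ and the derivatives $F_a(\theta),F_{ab}(\theta)$ are uniformly bounded.

Let $L=\Delta_\omega-F_aV_a$ and $S=\mathrm{tr}_\omega\omega_0$. The Chern–Lu inequality reads
$$\Delta_\omega\log S\ge\langle\mathrm{Ric}(\omega),\omega_0\rangle_\omega/S-CS .$$
We also have
$$V_aS=-\langle i\partial\bar\partial\theta_a,\omega_0\rangle_\omega+\mathrm{tr}_\omega\mathcal L_{V_a}\omega_0,\qquad F_{ab}\langle i\partial\theta_a\wedge\bar\partial\theta_b,\omega_0\rangle_\omega=F_{ab}\langle V_a,V_b\rangle_{\omega_0}.$$
Hence $L\log S\ge-CS$ wherever $S\ge1$. Next, $L\phi\le C-S$. Differentiating the equation gives $Ls=-s$ as before, so (4.3) implies
$$L\log(R-s)\ge-C(R-s)^{-2}.$$
Apply the maximum principle to $\log S-C_1\phi+2\log(R-s)$ on $\{s<R\}$, with $C_1$ large. It gives $(R-s)^2S\le C_R$.

Together with the volume equation and (4.8), this makes $\omega$ uniformly equivalent to $\omega_0$ on compact sets. So $\phi$ is locally bounded in $C^{1,\alpha}$, and $e^{F(\theta)-\phi}$ is locally bounded in $C^\alpha$. For the complex Monge–Ampère equation, a bounded Laplacian and a positive Hölder right side give an interior $C^{2,\alpha'}$ bound [Wa]. Schauder estimates then bound all derivatives.

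A subsequence converges smoothly to an invariant Kähler metric $\omega$ on $X$ satisfying
$$\mathrm{Ric}(\omega)+i\partial\bar\partial f=\omega,\qquad f=\xi\cdot\theta,$$
with $\nabla^{1,0}f$ holomorphic. Estimates (4.3) and (4.5)–(4.8) pass to the limit. So $\sqrt{2+s}$ is proper and Lipschitz, and $\omega$ is complete. This proves Theorem 3(a). ∎

## 5. Curvature growth: proof of Theorem 3(b)

From now on $\varphi$ is the limiting potential and $u$ is its Legendre transform. By (4.6), $u$ is bounded on bounded subsets of $\hat P$, and $\nabla\varphi$ is a diffeomorphism onto $\operatorname{int}\hat P$. It pushes $\mu$ forward to $\nu$. The function $u$ is even in $p$ and bounded below.

### 5.1. The equation on slices

Choose $s_0>1$ so that all functions of type (c) are positive on $\Delta\times[s_0-1,\infty)$. For $s\ge s_0$ put $t=\log s$ and $t_0=\log s_0$. By convexity, $u_s$ is bounded on $\operatorname{int}\Delta$, locally uniformly in $s$.

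With $Y'=(\rho,y)$, define
$$\psi^t(Y')=\min_\tau(\varphi-s\tau),\qquad Z(t)=\int_{\rho>0}e^{-\psi^t}\sinh^k\!\rho\,dY',\qquad A(s)=\int u(x,s)\,d\nu_*(x).$$
The function $\psi^t$ is the Legendre transform of $u(\cdot,s)$ on $\hat\Delta$. Let $\mu_t=e^{a(x,t)}\nu_*$ be the push-forward of $Z^{-1}e^{-\psi^t}\sinh^k\rho\,dY'$ under $\nabla\psi^t$. Integration by parts, as in (4.4), gives
$$\int q\,d\mu_t=0,\qquad\int p\,d\mu_t\ge k.\tag{5.1}$$

We have $\det D^2\varphi=\varphi_{\tau\tau}\det D^2\psi^t$ and $\partial_tu=s\tau$. So the limit of (4.2) becomes
$$\partial_tu=\lambda\cdot x+a+\eta+C(t),\tag{5.2}$$
where $C(t)$ is independent of $x$, and
$$\lambda=\zeta+(0,\xi_q)=:(\gamma,\lambda_q),\qquad e^{-\eta}=\frac{\xi_s\varphi_{\tau\tau}}s\prod_{\rm(c)}\Big(\frac{\ell_j}s\Big)^{n_j-1}.$$
Since $1/\varphi_{\tau\tau}\le u_{ss}$, we have, uniformly in $x$ as $t\to\infty$,
$$e^\eta\le(1+o(1))\,\xi_s^{-1}\,\partial_t(u_s).\tag{5.3}$$
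The next two lemmas show that $\eta$ and $a$ are negligible on average.

**Lemma 4.** *We have $\eta\ge-o(1)$ uniformly in $x$. Moreover $A(s)\le Cs\log s$ and $\int_{t_0}^t\!\int|\eta|\,d\nu_*\,dt'=o(t)$.*

*Proof.* The soliton identities give $|\partial f|^2=f+n-R_\omega$, and $R_\omega\ge0$ on a complete shrinker [Ch]. Together with (4.3), this gives $\xi_s|\partial s|\le\sqrt{\xi_ss}+C$. The first claim follows.

Regard $D=\varphi-k\rho$ as a function on $\operatorname{int}P$. By convexity and Jensen's inequality,
$$D=(x-x_0)\cdot\nabla_xu+su_s-u\ \ge\ su_s-u(x_0,s)\ \ge\ su_s-A(s).$$
Hence $\int D\,d\nu_*\ge sA'-A$. The right side is nondecreasing in $s$, because $A$ is convex.

For $0<\varepsilon<1$, (4.5) gives
$$\int e^{(1-\varepsilon)D}d\nu\le\int_{\rho>0}e^{-\varepsilon D}dY<\infty .$$
For $s\ge s_0$ we have $d\nu\ge ce^{-\xi_ss}d\nu_*\,ds$. By Jensen's inequality, $e^{(1-\varepsilon)(sA'-A)-\xi_ss}$ is therefore integrable on $[s_0,\infty)$. By monotonicity,
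$$(1-\varepsilon)(sA'-A)\le\xi_ss+C_\varepsilon .$$
Integrating $(A/s)'=(sA'-A)/s^2$ shows that $A/s$, and then $A'$, is at most $(\xi_s+o(1))\log s$.

Now (5.3) gives $\int_{t_0}^t\!\int e^\eta\,d\nu_*\,dt'\le(1+o(1))t$. Since $|\eta|\le e^\eta-1+2\eta_-$, the last claim follows. ∎

**Lemma 5.** $\int_{t_0}^t\!\int|a|\,d\nu_*\,dt'=o(t)$.

*Proof.* Consider the Ding-type functional $\Phi(t)=A(e^t)-\log Z(t)$. We first show that it is bounded below.

Let $Y'_0=\nabla_xu(x_0,s)$, and subtract from $u(\cdot,s)$ its tangent plane at $x_0$. The result is convex and nonnegative, vanishes at $x_0$, and has $\nu_*$-integral $J=A(s)-u(x_0,s)$. So it is at most $CJ$ on a fixed ball about $x_0$. By convexity it is at most $J$ on a smaller ball of fixed radius $c$. Therefore
$$\psi^t\ge k\rho+c|Y'-Y_0'|-A(s).$$
This gives $Z\le Ce^A$, that is, $\Phi\ge-C$.

Next, $(\log Z)'=\int\partial_tu\,d\mu_t$. By (5.1) and (5.2), for almost every $t$,
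$$\Phi'=\gamma\Big(k-\int p\,d\mu_t\Big)+\int(a+\eta)\,d\nu_*-\int(a+\eta)\,d\mu_t .$$
The first term is nonpositive, since $\gamma>0$. The relative entropy $\int a\,d\mu_t$ is nonnegative, and $\int\eta\,d\mu_t\ge-o(1)$. Using $\int e^ad\nu_*=1$, we obtain
$$\Phi'\le-\int(e^a-1-a)\,d\nu_*+\int|\eta|\,d\nu_*+o(1).$$
By Lemma 4 and the lower bound on $\Phi$, we get $\int_{t_0}^t\!\int(e^a-1-a)\,d\nu_*\,dt'=o(t)$. Finally, $|a|\le\varepsilon+C_\varepsilon(e^a-1-a)$ for every $\varepsilon>0$. ∎

Put $U(x,t)=u(x,e^t)-A(e^t)-t\lambda\cdot(x-x_0)$. By (5.2),
$$\partial_tU=a+\eta-\int(a+\eta)\,d\nu_*.\tag{5.4}$$
The two lemmas give $\int|U|\,d\nu_*=o(t)$. Since $U$ is convex in $x$, it follows that
$$u(x,e^t)=A(e^t)+t\lambda\cdot(x-x_0)+o(t)\quad\text{locally uniformly in }\operatorname{int}\Delta.\tag{5.5}$$

### 5.2. Small orbits

Fix $\varepsilon\in(0,\frac14)$. Constants may now depend on $\varepsilon$. Set
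$$I=[t,(1+\varepsilon)t],\qquad p_t=\exp\Big(-\frac{(k-2\varepsilon)\gamma t}{k+1}\Big).$$

**Lemma 6.** *For every large $t$ there is a point of $X^\circ$ at which $\log s\in I$, $\ 1<\rho\le Ct$ and $\varphi_\rho\le p_t$.*

*Proof.* We first show that $\{\rho\le1\}$ has very small mass. Testing the Legendre transform at $x=(\varepsilon,q)$ with $|q|\le\varepsilon$, and using (5.5), gives
$$\psi^t\ge\varepsilon|y-t\lambda_q|-A+(k-\varepsilon)\gamma t-o(t)\qquad(\rho\ge0).$$
On the other hand, $\psi^t$ is uniformly Lipschitz. At $Y_0'=(\rho_0,y_0)$ we have $\rho_0\ge0$ and $\psi^t=k\rho_0-u(x_0,s)$. Integrating over the unit ball about $(\rho_0+2,y_0)$ gives $Z\ge ce^{u(x_0,s)}\ge e^{A-o(t)}$. Therefore
$$\mu_t\{\rho\le1\}\le e^{-(k-\varepsilon)\gamma t+o(t)}.\tag{5.6}$$

Next we bound the time average of the density of $\mu_t$ from below on $\mathcal B=\{0<p\le\varepsilon,\ |q|\le\varepsilon\}$. Use (5.5) at $p=\varepsilon$ and $p=2\varepsilon$, together with the convexity and evenness of $u$ in $p$. This gives
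$$0\le\rho=u_p\le Ct,\qquad|U|\le Ct\qquad\text{on }\mathcal B .$$
By Lemma 4, $-C\le u\le Cs\log s$ on $\mathcal B$. Convexity in $s$ then gives $-C\le u_s\le Ct$ there.

So (5.3) gives $\int_I\eta(x,t')\,dt'\le Ct$ for every $x\in\mathcal B$. Integrating (5.4) over $I$ yields $\int_Ia(x,t')\,dt'\ge-Ct$. By Jensen's inequality,
$$\frac1{|I|}\int_Ie^{a(x,t')}dt'\ge c>0\qquad\text{for every }x\in\mathcal B.\tag{5.7}$$

Suppose that $\rho\le1$ on $\mathcal B\cap\{p\le p_t\}$ for all times in $I$. This set has $\nu_*$-measure at least $cp_t^{k+1}$. Then (5.6) and (5.7) give
$$ce^{-(k-2\varepsilon)\gamma t}\le e^{-(k-\varepsilon)\gamma t+o(t)},$$
which is false for large $t$. ∎

By [CZ], $f\ge c\operatorname{dist}(o,\cdot)^2-C$. So the point of Lemma 6 lies within distance $Ce^{(1+\varepsilon)t/2}$ of $o$.

Starting from this point, decrease $\rho$ to $0$ with $(y,\tau)$ fixed. By (2.2) and Cauchy–Schwarz, this path has length at most $C\sqrt{tp_t}\to0$. Along it, (2.3) gives
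$$\int_0^1E\sinh^k\!\rho\,d\rho=\sinh^k(1)\,\varphi_\rho(1,y,\tau)\le Cp_t .$$
We conclude that
$$E\le Cp_t\quad\text{at some point of }B\big(o,Ce^{(1+\varepsilon)t/2}\big).\tag{5.8}$$

### 5.3. Small orbits force large curvature

**Lemma 7.** *Let $SO(l)$, $l\ge3$, act isometrically without fixed points on a complete Riemannian manifold. Let $K_a$ be the Killing fields of an orthonormal basis of $\mathfrak{so}(l)$, and let $E=\sum|K_a|^2$. For every point $x$, some sectional curvature within distance $C\sqrt{E(x)}$ of $x$ is at least $c/E(x)$. The constants depend only on $l$.*

*Proof.* For a Killing field $K$ and any vector $V$,
$$\nabla_KK=-\tfrac12\nabla|K|^2,\qquad\tfrac12\nabla^2|K|^2(V,V)=|\nabla_VK|^2-\sec(K,V)\,|K\wedge V|^2 .$$
The function $E$ is invariant, so $\sum_bK_b(K_bE)=0$. Expanding this identity gives
$$\sum_{a,b}\sec(K_a,K_b)\,|K_a\wedge K_b|^2=\sum_{a,b}|\nabla_{K_a}K_b|^2-E\,|\nabla\sqrt E|^2 .$$
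The Killing form of $\mathfrak{so}(l)$ is a nonzero multiple of the standard inner product. So for some $c_0>0$,
$$\sum_{a,b}|\nabla_{K_a}K_b|^2\ge\tfrac14\sum_{a,b}|[K_a,K_b]|^2=2c_0^2E .$$

By completeness, $\sqrt E+c_0\operatorname{dist}(x,\cdot)$ attains its minimum at some point $x'$. At that point,
$$E(x')\le E(x),\qquad\operatorname{dist}(x,x')\le\sqrt{E(x)}/c_0,\qquad|\nabla\sqrt E|(x')\le c_0 .$$
Thus the curvature sum at $x'$ is at least $c_0^2E(x')>0$. Since $\sum|K_a\wedge K_b|^2\le E^2$, some sectional curvature at $x'$ is at least $c_0^2/E(x)$. ∎

Lemma 7 and (5.8) give $\mathcal K\big(Ce^{(1+\varepsilon)t/2}\big)\ge c/p_t$ for all large $t$. Hence
$$\liminf_{r\to\infty}\frac{\log\mathcal K(r)}{\log r}\ge\frac{2(k-2\varepsilon)\gamma}{(1+\varepsilon)(k+1)} .$$
Letting $\varepsilon\to0$ proves Theorem 3(b), and with it Theorems 1 and 2. ∎
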